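# A proof of the shear-free perfect fluid conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a shear-free barotropic perfect fluid solution of Einstein's equations with $\mu+p\neq0$ cannot both expand and rotate. The equation of state and the cosmological constant are arbitrary, and no symmetry or analyticity is assumed.

## 1. Introduction

Let $(M,g)$ be a Lorentzian 4-manifold and $u$ a unit timelike vector field with expansion $\Theta$, shear $\sigma$ and vorticity $\omega$. All data are $C^\infty$.

**Theorem.** *Suppose that*
$$\operatorname{Ric}^g-\tfrac12\operatorname{Scal}^g g+\Lambda g=(\mu+p)\,u^\flat\otimes u^\flat+p\,g,\qquad dp\wedge d\mu=0,\qquad \sigma=0 .$$
*Then $(\mu+p)\,\Theta\,\omega=0$ at every point.*

This is the *shear-free fluid conjecture*, which goes back to Treciokas and Ellis [TE] in 1971. The Newtonian analogue is false.

**Previous results.** The conjecture was proved for dust by Ellis [E] and for $p=\mu/3$ in [TE]. Slobodeanu [S] proved it for constant $p/\mu$, with six values excepted. Van den Bergh and Slobodeanu [VS] completed the case of a linear equation of state, with cosmological constant.

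For a general equation of state it was known under additional hypotheses, including:

- acceleration parallel to vorticity [WC];
- vanishing magnetic Weyl tensor [C];
- $\Theta$ functionally dependent on $\mu$ [LC];
- divergence-free electric Weyl tensor [V+].

The linearisation about Robertson–Walker spacetimes was treated in [N+], up to an exceptional equation of state. A general proof was announced in the 2021 preprint [GE], but the later survey [V] still treats the conjecture as open, and I know of no accepted proof.

**What is new.** The theorem covers every equation of state without any additional hypothesis. The proof uses none of the results above and needs no computer algebra.

**Method.** In classifying harmonic morphisms with one-dimensional fibres, Bryant [B] writes the metric in terms of a metric and a connection form on the leaf space and one function on the total space. He then prolongs the resulting overdetermined system and studies its integrability conditions. A shear-free barotropic fluid has a normal form of the same kind. For linear equations of state this link was exploited in [S], following Pantilie [P].

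We use two integrability conditions to show that the first derivatives of Bryant's function are algebraic over the field generated by the equation of state and the functions on the leaf space. We then place a non-archimedean absolute value on that field and compare orders of magnitude. This replaces the elimination of variables. The notion of bounded derivation used here comes from the theory of valued differential fields [ADH].

## 2. The equations

Suppose that $(\mu+p)\Theta\omega\ne0$ at some point. We work near that point and derive a contradiction. Absorb $\Lambda$ into $\mu$ and $p$.

### 2.1 The normal form

Since $u(\mu)=-(\mu+p)\Theta\neq0$, the pressure is a smooth function of $\mu$. Define $s$, vanishing at our point, and positive functions $a,L,N$ of $s$ by
$$\frac{d\mu}{ds}=-3(\mu+p),\qquad a=e^s,\qquad \frac{d\log L}{ds}=c:=3\frac{dp}{d\mu},\qquad N=\frac La .$$
Then $u(s)=H:=\Theta/3$.

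Euler's equation says that the acceleration is the spatial gradient of $\log L$. Equivalently, $\theta=-u^\flat/L$ satisfies $\iota_ud\theta=0$. The condition $\sigma=0$ says that $h=a^{-2}(g+u^\flat\otimes u^\flat)$ is invariant along the flow. In coordinates $(t,x)$ with $\partial_t=Lu$ we therefore have
$$g=-L(s)^2\theta^2+a(s)^2h,\qquad (d\theta)_{ij}=2\epsilon_{ijl}b_l. \tag{1}$$
Here $h$ is a Riemannian metric, and $b$ a divergence-free vector field, on the 3-dimensional space of flow lines. Tensors on that space are called *basic*. Since $\omega\ne0$, we have $b\neq0$.

### 2.2 Notation

The symbols $\cdot$, $\times$, $\nabla$, curl, div, Ric and $R$ (scalar curvature) refer to $h$. We write $v^2=v\cdot v$. Juxtaposition of vectors is the symmetric product, and $\langle\ \rangle$ is the symmetric trace-free part. For a symmetric tensor $A$, the tensors $v\times A$ and $\operatorname{curl}A$ are the symmetric parts of $\epsilon_{ilr}v_lA_{rj}$ and $\epsilon_{ilr}\nabla_lA_{rj}$.

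Choose a basic oriented orthonormal frame $e_1,e_2,e_3=n$ with $b=\beta n$. Write $v=v_3n+v_\perp$, and put
$$K=\operatorname{sym}\nabla b,\quad C=\operatorname{curl}b,\quad \tau=n\cdot\operatorname{curl}n,\quad \kappa=\nabla_nn,\quad V=\kappa-d_\perp\log\beta .$$
Then
$$\operatorname{curl}(fn)=f\tau n+(df-f\kappa)\times n,\qquad C=\tau b-V\times b,\qquad \operatorname{div}K=\operatorname{Ric}b-\tfrac12\operatorname{curl}C. \tag{2}$$
If $\tau\neq0$, then $d_\perp f=0$ implies $df=0$, because $[e_1,e_2]\cdot n=-\tau$.

Since $\Theta\ne0$, we may use $(s,x)$ as coordinates. **From now on a prime, or $\partial$, means $\partial/\partial s$ at fixed $x$, while $d$, $\nabla$, curl and div act at fixed $s$.**

Let $D$ be the covariant derivative along $\ker\theta$. It commutes with $\partial_t$. The unknowns are
$$w=Ds,\qquad \eta=aH\neq0 .$$
In terms of them,
$$D=\nabla+w\otimes\partial,\qquad \partial_t=N\eta\,\partial,\qquad [D_i,D_j]=(\text{curvature of }h)-2\epsilon_{ijl}b_l\,\partial_t. \tag{3}$$

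We use the following functions of $s$ alone:
$$m=a^2\mu,\qquad q=a^2(\mu+p)=\frac{q_0}{a^2N},\qquad P=1+c,\qquad k=3c-1,\qquad Q=c'+c^2-2c-1 .$$
Here $q_0$ is a nonzero constant, and $N'=(c-1)N$. When $P\ne0$ we also put
$$\lambda=c+\frac QP=\frac{c'+(2c+1)(c-1)}{P},\qquad \nu=4\lambda-5(c-1).$$
Finally, let
$$\chi=\frac{H'}H,\quad \ell=\frac{d\eta}\eta,\quad J=D\eta-\eta w=\eta(\chi w+\ell),\quad z=\frac wL,\quad Y=\frac w{N\eta}.$$

From $\partial_tw=D(N\eta)$ and (3) we get
$$w'=cw+J/\eta,\qquad D_iw_j=S_{ij}+\tfrac13\Delta\, h_{ij}-N\eta\,\epsilon_{ijl}b_l, \tag{4}$$
where $S=\langle Dw\rangle$ and $\Delta=\operatorname{tr}Dw$. It follows that
$$Y'=\frac{\ell}{N\eta},\qquad \operatorname{curl}Y=-2b. \tag{5}$$

### 2.3 Einstein's equations

Use the orthonormal frame $E_0=u$, $E_i=a^{-1}D_i$. The acceleration has components $\alpha=cw/a$, and the vorticity, up to sign, has components $\varpi=Nb/a$. A tilde denotes the horizontal connection of $a^2h$. The Levi-Civita connection of (1) is determined by
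$$\nabla^g_{E_0}E_i=\alpha_iE_0-\epsilon_{ijl}\varpi_lE_j,\qquad \nabla^g_{E_i}E_j=\tilde\nabla_{E_i}E_j+(H\delta_{ij}-\epsilon_{ijl}\varpi_l)E_0 .$$
This gives the usual shear-free $1+3$ formulas
$$\begin{aligned}
\operatorname{Ric}^g_{00}&=-3u(H)-3H^2+\widetilde{\operatorname{div}}\,\alpha+\alpha^2+2\varpi^2,\\
\operatorname{Ric}^g_{0i}&=-\big(2\tilde\nabla H+\widetilde{\operatorname{curl}}\,\varpi+2\alpha\times\varpi\big)_i,\\
\operatorname{Ric}^g_{ij}&=\big(\widetilde{\operatorname{Ric}}-\operatorname{sym}\tilde\nabla\alpha-\alpha\alpha-2\varpi\varpi\big)_{ij}+\big(u(H)+3H^2+2\varpi^2\big)\delta_{ij}.
\end{aligned}$$
By conformal rescaling,
$$a^2\widetilde{\operatorname{Ric}}=\operatorname{Ric}-\operatorname{sym}Dw+ww-(\Delta+w^2)h,\qquad a^2\operatorname{sym}\tilde\nabla\alpha=c\operatorname{sym}Dw+(c'-2c)ww+cw^2h .$$

Einstein's equations thus become
$$PS+Q\langle ww\rangle=Z:=\langle\operatorname{Ric}-2N^2bb\rangle, \tag{E1}$$
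$$J=-\tfrac N2\,(C+k\,w\times b), \tag{E2}$$
$$4\Delta+2w^2=R+6N^2\beta^2+6\eta^2-2m, \tag{E3}$$
$$3\eta^2\chi=(c-2)\Delta+(c'+c^2+c-1)w^2+5N^2\beta^2+\tfrac12R-\tfrac32q. \tag{E4}$$
Equation (E4) is Raychaudhuri's equation with $m$ eliminated by (E3).

We record three reformulations. First, (4) and (E2) give
$$z'=-\frac{C+k\,w\times b}{2a^2H}. \tag{6}$$
Second, the components of (E2) are
$$\chi w_3+\ell_3=-\frac{N\beta\tau}{2\eta},\qquad \frac N{2\eta}(kw_\perp-V)\times b+\chi w_\perp+\ell_\perp=0. \tag{7}$$
Third, put
$$\Xi=\eta^{-1}\operatorname{sym}\nabla(\eta w),\qquad \Gamma=c'+(2c+1)(c-1)+P\chi ,$$
so that $\Gamma=P(\lambda+\chi)$ when $P\neq0$. Since $\operatorname{sym}Dw=\Xi+(c+\chi)ww$, equations (E1) and (E4) read
$$\langle\Gamma ww+2N^2bb+P\,\Xi\rangle=\langle\operatorname{Ric}\rangle, \tag{8}$$
$$3\chi(\eta^2+w^2)=\Gamma w^2+5N^2\beta^2+(c-2)\operatorname{tr}\Xi+\tfrac12R-\tfrac32q. \tag{9}$$

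### 2.4 Two integrability conditions

**Lemma 1.** *We have*
$$4\eta^2\chi\,b=\operatorname{curl}C+(c-2)\,w\times C+\big(3c'+k(c-2)\big)\,w\times(w\times b)+k\big(Sb-\tfrac23\Delta b-\nabla_wb\big). \tag{10}$$
*If $P\neq0$, then also*
$$\nu\beta w_3\,w_\perp+\Big[\operatorname{curl}C+(c-2)\,w\times C-k\nabla_wb+\tfrac kP\operatorname{Ric}b\Big]_\perp=0, \tag{11}$$
$$\begin{aligned}P^2N\big\langle\eta K+3b\,(\lambda\eta w+J)\big\rangle&+P\big(\operatorname{curl}\operatorname{Ric}-2N^2\operatorname{curl}(bb)\big)+2c^2\,w\times\operatorname{Ric}\\&=2(3c^2-2c-3)N^2\,b\,(w\times b).\end{aligned} \tag{12}$$

*Proof.* Write $\operatorname{curl}_D$ for the curl formed with $D$. By (3), $\operatorname{curl}_DD\eta=-2N\eta\eta'b$. Substituting $D\eta=\eta w+J$ gives
$$-2N\eta^2\chi\,b=\operatorname{curl}_DJ-w\times J.$$
Insert (E2) and use $\operatorname{curl}_D(w\times b)=Sb-\frac23\Delta b-\nabla_wb$. This gives (10). Its perpendicular part is (11), by (E1) and the identity $3c'+k(c-2)-k(\lambda-c)=\nu$.

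Next apply $\operatorname{curl}_D$ to the first index of $Dw$ in (4), and take the symmetric trace-free part. By (3) and the expression of 3-dimensional curvature through Ric,
$$\operatorname{curl}_DS+N\langle\eta K+3b\,(c\eta w+J)\rangle+w\times\operatorname{Ric}=0 .$$
Now $S=Z/P-(\lambda-c)\langle ww\rangle$, and (4) gives $\operatorname{curl}_D(ww)=-3N\eta\langle bw\rangle-w\times S$. Hence
$$\frac{\operatorname{curl}_DZ}{P}+\frac{c^2-2c-1}{P^2}\,w\times Z+N\langle\eta K+3b\,(\lambda\eta w+J)\rangle+w\times\operatorname{Ric}=0 .$$
Finally,
$$\operatorname{curl}_DZ=\operatorname{curl}\operatorname{Ric}-2N^2\operatorname{curl}(bb)-4(c-1)N^2\,b\,(w\times b).$$
Substituting this and multiplying by $P^2$ gives (12). ∎

## 3. Formal series and three special cases

Replace every function by its Taylor series in $(s,x)$ at our point. Put
$$\mathcal B=\operatorname{Frac}\mathbb C[[x_1,x_2,x_3]],\qquad \Omega=\mathcal B((s)).$$
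All the equations above hold in the field $\Omega$, and $\eta,\beta,q,N$ are nonzero there. **From now on, equality and inequality refer to elements of $\Omega$**, and "basic" means having components in $\mathcal B$.

We shall use three elementary facts.

- The kernel of $\partial$ is $\mathcal B$.
- The fields $\mathbb C((s))$ and $\mathcal B$ are linearly disjoint over $\mathbb C$.
- Our quantities have real coefficients, so a sum of their squares vanishes only if each term does.

The next two lemmas treat known cases of the conjecture. We need them for formal series, so we give proofs.

**Lemma 2.** $w_\perp\neq0$.

*Proof.* Suppose $w_\perp=0$. By (2) and (5), $\tau\ne0$ and $Y=-2b/\tau$. Thus $Y'=0$, so $d\eta=0$. Equation (E2) now gives $C=\tau b$. Then $\operatorname{curl}Y=-2b$ gives $d_\perp\tau=0$, so $\tau$ is constant. By (7), $\eta^2\chi=\tau^2/4$.

Equations (8) and (9) become
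$$\langle\operatorname{Ric}\rangle=G\langle bb\rangle+G_1K,\qquad R=\tfrac32\tau^2+3q-2G\beta^2,$$
where
$$G=2N^2+4\Gamma N^2\eta^2/\tau^2,\qquad G_1=-2PN\eta/\tau,\qquad dG=dG_1=0.$$
Since $C=\tau b$, we have $Kb=\nabla_bb=\frac12d(\beta^2)$. So (2) gives $\operatorname{div}K=qb+\frac12G_1d(\beta^2)$. The Bianchi identity $\operatorname{div}\langle\operatorname{Ric}\rangle=\frac16dR$ becomes
$$\tfrac12(G+G_1^2)\,d(\beta^2)+G_1q\,b=0 .$$
Taking the curl gives $G_1q\tau=0$. Hence $P=0$.

Thus $c=-1$, $\Gamma=2$, and $G=8N^2(\eta^2+\tau^2/4)/\tau^2\neq0$. From $N'=-2N$ and $(\eta^2)'=2(\eta^2+\tau^2/4)$ we get $G'=-2G$. But $G\langle bb\rangle=\langle\operatorname{Ric}\rangle$ is basic, a contradiction. ∎

**Lemma 3.** $c\ne-1$ *and* $c\neq1$.

*Proof.* Suppose $c=-1$. Then (E1) reads $2\langle ww+N^2bb\rangle=\langle\operatorname{Ric}\rangle$. Applying $\partial$ shows that $ww'-2N^2bb$ is a multiple of $h$. Evaluate this quadratic form on $w\times b$, whose square is nonzero by Lemma 2: the multiple is zero. Now evaluate it on a vector orthogonal to $w$ but not to $b$. This gives a contradiction.

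Suppose $c=1$. Then $N$ is constant, $Z$ is basic, and $q$ is a constant multiple of $a^{-2}$. Put
$$\phi=1/a,\qquad y=D\phi=-\phi w,\qquad v=\partial_t\phi,\qquad \psi=\tfrac13\operatorname{tr}Dy.$$
Write $\equiv$ for componentwise congruence modulo the $\mathcal B$-span of $\phi,y_1,y_2,y_3$. Equations (E1) and (E2) become
$$\langle Dy\rangle=-\tfrac12\phi Z,\qquad \partial_ty=Dv=\tfrac12N^2(\phi C-2y\times b)\equiv0 .$$
Hence $D\partial_tv\equiv\frac12N^2vC$. By (3),
$$\operatorname{div}_D\operatorname{sym}Dy=3D\psi+\operatorname{Ric}y+3Dv\times b+vC .$$
The left side is $\equiv D\psi$, so $D\psi\equiv-\frac12vC$. Therefore $D(\psi+N^{-2}\partial_tv)\equiv0$.

By (E4), $\psi+N^{-2}\partial_tv=\phi\,(q/2+\text{basic})$. It follows that $q\phi w\equiv0$. That is, $qw=Aw+v_0$ for a basic matrix $A$ and a basic vector $v_0$. Since $q$ is transcendental over $\mathcal B$, the vector $w=(q-A)^{-1}v_0$ is a rational function of $q$ vanishing at infinity.

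On the other hand, substitute (E1) and (E4) into (10). The terms in $\Delta$ and the terms quadratic in $w$ cancel. What remains expresses $qb$ as an affine function of $w$ with basic coefficients. This is impossible at $q=\infty$. ∎

In particular $P\ne0$, so $\lambda$ is defined and (11) and (12) hold.

## 4. Absolute values

All absolute values $\|\cdot\|$ below are non-archimedean, real-valued and trivial on $\mathbb C$. Such an absolute value extends to any extension field. The norm of a tensor is the maximum of the absolute values of its frame components.

We write $f\preceq g$, $f\prec g$ and $f\asymp g$ for $\|f\|\le\|g\|$, $\|f\|<\|g\|$ and $\|f\|=\|g\|$. The symbols $O$, $o$ and $\max$ have the corresponding meanings, and $f\sim g$ means $f-g\prec g$. For vectors, the symmetric product satisfies $\|v_1v_2\|=\|v_1\|\|v_2\|$, by Gauss's lemma.

A derivation $\delta$ is *bounded* on a field if $\delta f\preceq f$ for all $f$ in that field. The following facts are standard; compare [ADH, Chapter 6].

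**Lemma 4.**

*(a) An absolute value on a field $\mathbb C\subset\mathcal K\subset\mathbb C((s))$ has an extension to the compositum $\mathcal{KB}$, called the Gauss extension, which is trivial on $\mathcal B$ and for which $e_1,e_2,e_3$ are bounded. If $\partial$ preserves $\mathcal K$ and is bounded on it, then $\partial$ is bounded on $\mathcal{KB}$.*

*(b) Let $E\subset E_1$ be an algebraic extension of valued fields containing $\mathbb C$. A derivation of $E_1$ that is bounded on $E$ is bounded on $E_1$.*

*Proof.* (a) For $f_i\in\mathcal K$ and $\mathbb C$-linearly independent $g_i\in\mathcal B$, set $\|\sum f_ig_i\|=\max\|f_i\|$. This is well defined by linear disjointness. It is multiplicative because the tensor product over $\mathbb C$ of $\mathcal B$ with the residue field of $\mathcal K$ is a domain. Boundedness is clear on such sums and passes to quotients.

(b) Let $y\in E_1$, and work in the completion of $E_1$. The restriction of the derivation $\delta$ to $E$ extends by continuity to $\hat E$, and then uniquely to $\hat E(y)$. This extension agrees with $\delta$ on $E(y)$. The residue characteristic is zero, so $[\hat E(y):\hat E]=ef$, the ramification index times the residue degree.

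By Hensel's lemma, the residue extension is generated by the class of a unit $\xi$ that is a root of a monic integral polynomial of degree $f$ with separable reduction. Differentiating that equation gives $\delta\xi\preceq1$. The powers $1,\xi,\dots,\xi^{f-1}$ form an orthogonal basis, so $\delta$ is bounded on $\hat E(\xi)$.

Units with residue 1 are $e$-th powers. Hence each of the $e$ cosets of the value group has a representative $r$ with $r^e\in\hat E(\xi)$, and so $\delta r\preceq r$. These representatives form an orthogonal basis of $\hat E(y)$ over $\hat E(\xi)$. Thus $\delta y\preceq y$. ∎

## 5. Estimates

In this section $\mathcal F\subset\Omega$ is a field that contains $\mathcal B,a,N,\mu,\eta$ and the components of $w$, and is closed under $\partial$ and the $e_i$. We assume that it carries an *admissible* absolute value, meaning that

- the absolute value is trivial on $\mathcal B$;
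- the $e_i$ are bounded;
- $c\preceq1$.

We do not assume that $\partial$ is bounded.

We have $\ell\preceq1$ and $\Xi\preceq w$. Moreover $\operatorname{curl}Y=-2b$ forces $Y\succeq1$, that is,
$$w\succeq N\eta. \tag{13}$$

Put $M_0=\max(1,Pw)$. The tensor $\Gamma ww+2N^2bb$ has determinant zero, so its trace is $\preceq$ its trace-free part. Thus (8) gives
$$\Gamma ww+2N^2bb\preceq M_0. \tag{14}$$
Reading off the components $33$, $31$ and $32$, we obtain:
$$\text{if }N^2\succ M_0,\text{ then }\ \Gamma w_3^2\sim-2N^2\beta^2\ \text{ and }\ w_\perp\preceq wM_0/N^2\prec w. \tag{15}$$

**Lemma 5.** *If $N\succ1$ and $3c^2-2c-3\asymp1$, then $w_\perp\prec w$.*

*Proof.* By (15) we may assume $N^2\preceq M_0$. Then $N^2\preceq Pw\preceq w$, and (14) gives $(\lambda+\chi)w\preceq1$. Hence
$$\lambda\eta w+J=\eta\big((\lambda+\chi)w+\ell\big)\preceq\eta .$$
By (13), the left side of (12) is $O(w)$. So $N^2w_\perp\preceq w$. ∎

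**Lemma 6.** *Assume $w_\perp\prec w$.*

*(a) We have $d_\perp\log Y_3=\kappa+o(1)$. If $\tau=0$, then $w_\perp\succeq N\eta$. If $\tau\ne0$, then $w_3\sim-2N\eta\beta/\tau$ and $V=-d_\perp\log\tau$.*

*(b) We have $\chi w\preceq\max(1,N/\eta)$. If $\eta\prec N$, then $kw_\perp=V+o(1)$.*

*(c) If $\tau\ne0$, $N\succ1$ and $\eta\prec N$, then $N^2\succ M_0$, $\chi\sim\tau^2/(4\eta^2)$ and $\Gamma\sim-2\chi$.*

*(d) If $P\asymp1$ and $w\succ1$, then*
$$(\lambda+\chi)w_\perp=-\ell_\perp-\kappa+o(1), \tag{16}$$
$$\nu w_\perp=(c-2)V+k\kappa+o(1). \tag{17}$$

*Proof.* (a) By (2) and (5),
$$\tau Y_3n+(dY_3-Y_3\kappa)\times n=-2b+O(Y_\perp),$$
and $Y_\perp\prec Y_3$. The perpendicular component gives the first claim. The $n$-component gives $Y_\perp\succeq1$ if $\tau=0$, and $Y_3\sim-2\beta/\tau$ otherwise. In the latter case the basic vector $d_\perp\log(\beta/\tau)-\kappa$ is $o(1)$, hence zero.

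(b) The first equation of (7) gives the bound on $\chi w$. If $\eta\prec N$, then $\chi w_\perp$ and $\ell_\perp$ are $o(N/\eta)$, and the second equation of (7) gives the rest.

(c) By (a), $w\asymp N\eta\prec N^2$, so $M_0\prec N^2$. Insert the formula for $w_3$ from (a) into (7) and (15).

(d) For $i=1,2$, part (a) gives
$$\Xi_{3i}=\tfrac12w_3\big(e_i\log(\eta w_3)+\kappa_i\big)+O(w_\perp)=w_3\big(\ell_i+\kappa_i+o(1)\big).$$
So (16) is the $3i$ component of (8) divided by $Pw_3$. Equation (17) is (11) divided by $\beta w_3$, using $n\times C=-\beta V$. ∎

Call $c$ *generic* if $f(c)\asymp1$ for every nonzero polynomial $f$ with coefficients in $\mathcal B$.

**Lemma 7.** *Suppose that $\partial$ is bounded, $N\succeq1$, $\eta\succ1$, $\lambda\prec1$ and $w_\perp\prec w$. Then neither of the following can hold:*

*(i) $c$ is generic;*

*(ii) $\eta\succ N$, and $c+1\asymp c-1\asymp c^2+1\asymp1$.*

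*Proof.* Suppose one of them holds. By (13) and Lemma 6(b), $w\succ1$ and $\chi\prec1$. Since $\nu\sim-5(c-1)\asymp1$, equation (17) gives
$$w_\perp=-\frac{(c-2)V+k\kappa}{5(c-1)}+o(1). \tag{18}$$
So $w_\perp\preceq1\prec N\eta$, and Lemma 6(a) shows that $\tau\ne0$.

By (16), $\ell_\perp=-\kappa+o(1)$. Hence (4) gives $w_\perp'-cw_\perp=-\kappa+o(1)$. We may differentiate (18), because $\partial$ is bounded. Using $c'=-(2c+1)(c-1)+o(1)$, we find
$$w_\perp'-cw_\perp=\frac{(c^2+1)V+(3c^2-5c-2)\kappa}{5(c-1)}+o(1).$$
Comparing the two expressions,
$$(c^2+1)V+(3c^2-7)\kappa\prec1 .$$
In case (i) this forces $V=\kappa=0$. In case (ii), the second equation of (7) gives $\ell_\perp\prec1$. So $\kappa=0$, and again $V=0$.

Thus $d_\perp\beta=d_\perp\tau=0$. Hence $\beta$ and $\tau$ are constant, $C=\tau b$, and $\operatorname{div}n=0$.

For $i,j\in\{1,2\}$ we have $\Xi_{ij}=w_3(\operatorname{sym}\nabla n)_{ij}+O(1)$. By (8), the trace-free part of this $2\times2$ block is $O(1)$. Since $w_3\succ1$, the trace-free part of the corresponding block of $\operatorname{sym}\nabla n$ vanishes. Together with $\kappa=0$ and $\operatorname{div}n=0$, this gives $K=0$.

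By (2), $\operatorname{Ric}b=\frac12\operatorname{curl}C=\frac12\tau^2b$. Equation (11) now reduces to $\nu\beta w_3w_\perp=O(w_\perp)$. Hence $w_\perp=0$, contradicting Lemma 2. ∎

## 6. Algebraicity

Define two subfields of $\mathbb C((s))$, both closed under $\partial$:
$$\mathcal K_1=\mathbb C(N,c,c',c'',\dots),\qquad \mathcal K=\mathcal K_1(a,\mu).$$

**Lemma 8.** *Let $E$ be $\mathcal K_1\mathcal B$ or $\mathcal{KB}$. If $\eta$ is algebraic over $E$, then so are the components of $w$.*

*Proof.* The derivatives of $\eta$ are algebraic over $E$. Equation (E2) is the linear system
$$\eta\chi\,w+\tfrac12Nk\,w\times b=-\tfrac12NC-d\eta .$$
Its determinant is $\eta\chi\,(\eta^2\chi^2+N^2k^2\beta^2/4)$, which is nonzero if $\chi\ne0$.

If $\chi=0$, then $H$ is basic, so $a=\eta/H$ and $L=Na$ are algebraic over $E$. By (6), $\big(z-C/(4a^2H)\big)\cdot b$ is basic, so $w_3$ is algebraic. If $k\ne0$, the linear system determines $w_\perp$. If $k=0$, then (6) shows that the whole vector $z-C/(4a^2H)$ is basic. ∎

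**Proposition 9.** *If $\lambda\ne0$, then $\eta$ and $w$ are algebraic over $\mathcal K_1\mathcal B$, and $\mathcal K$ is algebraic over $\mathcal K_1$.*

*Proof.* By (E2), equation (12) expresses $\eta\langle K+3\lambda bw\rangle$ as an affine function of $w$ over $\mathcal K_1\mathcal B$. The linear map $v\mapsto\langle bv\rangle$ is injective. Applying a left inverse gives
$$w=A_0+\eta^{-1}(A_1+A_2w), \tag{19}$$
where the vectors $A_0,A_1$ and the matrix $A_2$ have entries in $\mathcal K_1\mathcal B$.

Suppose that $\eta$ is transcendental over $\mathcal K_1\mathcal B$. Choose an absolute value on $\Omega$ that is trivial on $\mathcal K_1\mathcal B$ and has $\eta\succ1$. By (19), $w\preceq1$. Hence $DA_i=\nabla A_i+w\otimes A_i'\preceq1$ and $D\eta=\eta w+J\preceq\eta$. Applying $D$ to (19) gives $Dw\preceq\max(1,Dw/\eta)$, so $Dw\preceq1$. But by (4) the antisymmetric part of $Dw$ has size $N\eta\succ1$, a contradiction.

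So $\eta$ is algebraic over $\mathcal K_1\mathcal B$, and so is $w$, by Lemma 8. By (E3) and (E4), the same holds for $m$ and $q$. It therefore holds for $a$ and $\mu$, because $a^2=q_0/(qN)$ and $\mu=m/a^2$. By linear disjointness, $a$ and $\mu$ are algebraic over $\mathcal K_1$. ∎

**Proposition 10.** *If $\lambda=0$, then $\eta$ and $w$ are algebraic over $\mathcal{KB}$.*

*Proof.* By Lemma 8 it suffices to treat $\eta$. Suppose it is transcendental, and choose an absolute value on $\Omega$ that is trivial on $\mathcal{KB}$ and has $\eta\succ1$. We shall verify the hypotheses of Lemma 7(ii).

Put $X=\Delta-cw^2$. Since $Q=-cP$, equations (4), (E1) and (E3) give
$$L\,D_iz_j=D_iw_j-cw_iw_j=\frac{Z_{ij}}P+\frac X3h_{ij}-N\eta\,\epsilon_{ijl}b_l, \tag{20}$$
$$X-\tfrac32\eta^2+(c+\tfrac12)w^2\in\mathcal{KB}. \tag{21}$$
Also $3c'+2k(c-1)=-5(c-1)$, which is nonzero by Lemma 3. Substituting (E1) and (E4) into (10) gives
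$$5(c-1)\big[\tfrac23Xb+w\times(w\times b)\big]=\text{an affine function of }w\text{ over }\mathcal{KB}. \tag{22}$$
Hence $X\preceq\max(1,ww)$, and (21) yields $1\prec\eta\preceq w$.

Next we use $\langle D\partial_tz\rangle=\partial_t\langle Dz\rangle$. By (20), the right side is $N\eta\,(Z/(PL))'=O(w)$. By (6),
$$\partial_tz=-\tfrac12\big((N/a)C+kN^2z\times b\big).$$
When we apply $D$ and use (20), the term containing $X$ is antisymmetric and drops out. So
$$\langle D\partial_tz\rangle=-\tfrac12(kN^2)'\,w\,(z\times b)+O(w).$$
Since $(kN^2)'=-5(c-1)N^2\neq0$, we conclude that $w_\perp\preceq1$. In particular $w_3\asymp w$, and $J\preceq1$ by (E2).

The $b$-component of (22) now gives $X\preceq w$. By (4) and (20),
$$w'=cw+J/\eta\preceq w,\qquad \nabla w=(Dw-c\,w\otimes w)-w\otimes J/\eta\preceq w. \tag{23}$$

Let $E=\mathcal{KB}(w_3)$. Equation (11) is a linear system for $w_\perp$ over $E$. Its matrix is $\nu\beta w_3I+O(1)$, which is invertible, so $w_\perp$ has entries in $E$. Then $\eta^2\in E$ by (21) and (22).

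Let $\mathcal F$ be the algebraic closure of $E$ in $\Omega$. By (E2) and the formulas in (20)–(23), it is closed under $\partial$ and the $e_i$. Since $w_3\succ1$, a polynomial of degree $j$ in $w_3$ over $\mathcal{KB}$ has size $w_3^j$. So (23) shows that $\partial$ and the $e_i$ are bounded on $E$. By Lemma 4(b) they are bounded on $\mathcal F$.

The absolute value on $\mathcal F$ is therefore admissible, and all the conditions of Lemma 7(ii) hold. This is a contradiction. ∎

From now on, $\mathcal F$ is the algebraic closure of $\mathcal{KB}$ in $\Omega$. In all cases it contains $\eta$ and the components of $w$.

## 7. The case where $c$ and $N$ are algebraically dependent

Assume that $c$ and $N$ are algebraically dependent over $\mathbb C$. Since $c\ne1$, $N$ is not constant, so $c$ is algebraic over $\mathbb C(N)$.

### Puiseux expansions

*For some positive integer $r$, the field $\mathcal K$ embeds over $\mathbb C(a)$ in $\mathbb C((a^{1/r}))$, with $\partial$ corresponding to $a\,d/da$.*

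Suppose $\lambda\neq0$. We have $\mathcal K_1=\mathbb C(c,N)$, so by Proposition 9, $\mathcal K$ is a finite extension of $\mathbb C(a)$. The Newton–Puiseux theorem gives the embedding. The derivations agree because they agree on $\mathbb C(a)$.

Suppose $\lambda=0$. Then $(N^2)'+3N^2=(2c+1)N^2$ is constant. So $N^2=A_0a^{-3}+A_1$ with constants $A_0\neq0$ and $A_1$, and $c\in\mathbb C(a)$. Thus $\mathcal K=\mathbb C(a,N,\mu)$. If $\mu$ is algebraic over $\mathbb C(a,N)$, we argue as before.

Otherwise, embed $\mathbb C(a,N)$ in $\mathbb C((a^{1/2}))$. The expansion of $\mu'=-3q_0/(a^4N)$ lies in $a^{-5/2}\mathbb C[[a^3]]$, so it has a termwise antiderivative $\tilde\mu$. This series is transcendental over $\mathbb C(a,N)$: if it were algebraic, its normalised trace would be an antiderivative of $\mu'$ in $\mathbb C(a,N)$, and $\mu$ would lie in that field. So $\mu\mapsto\tilde\mu$ defines the embedding.

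By linear disjointness and Newton–Puiseux again, $\mathcal F$ embeds in the field of Puiseux series in $a$ over the algebraic closure of $\mathcal B$, compatibly with all the derivations. Give it the absolute value with $a\prec1$. Then $\partial$ and the $e_i$ are bounded, and
$$f\asymp a^\rho\quad\Longrightarrow\quad f'/f=\rho+o(1). \tag{24}$$
In particular $c=c_0+o(1)$ and $\chi=\chi_0+o(1)$ with $c_0,\chi_0\in\mathbb Q$. Also $c'\prec1$ and $\Gamma\preceq1$. The absolute value is admissible.

### The contradiction

*Step 1: $w\succ1$.* Suppose $w\preceq1$. Then $Dw\preceq1$. Equation (E1) gives $N\preceq1$, equation (10) gives $\eta^2\chi\preceq1$, and (E4) gives $q\preceq1$. This contradicts $qN=q_0a^{-2}\succ1$.

*Step 2: $w\asymp N\eta$, $1\preceq\eta\preceq N$ and $N\succ1$.* By (5) and Step 1, $Y'\preceq1/(N\eta)\prec Y$. Applying (24) to a largest component of $Y$ gives $Y\asymp1$. That is, $w\asymp N\eta$.

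By (14), $N\preceq w$, so $\eta\succeq1$. Thus $H=\eta/a\succeq a^{-1}$, and $\chi_0\le-1$ by (24). Hence $J=\eta(\chi w+\ell)\asymp\eta w$, and (E2) gives $\eta\preceq N$. Since $N\eta\succ1$, it follows that $N\succ1$. As $N\asymp a^{c_0-1}$, we have $c_0<1$.

*Step 3: $\eta\asymp1$ and $c_0=-1$.* The polynomial $3c^2-2c-3$ has no rational root, so Lemma 5 gives $w_\perp\prec w\asymp N\eta$. By Lemma 6(a), $\tau\ne0$. By Lemma 6(b), $N\eta\preceq N/\eta$. Therefore $\eta\asymp1$ and $\chi_0=-1$.

Lemma 6(c) gives $\Gamma\sim-2\chi$, that is,
$$(2c_0+1)(c_0-1)-(1+c_0)=2 .$$
The roots are $2$ and $-1$. Since $c_0<1$, we get $c_0=-1$.

*Step 4.* Now $P\prec1$, $k\asymp1$ and $w\asymp N$. So $M_0\prec N$, and (15) gives $w_\perp\prec1$. By Lemma 6(b), $V=0$. Equation (6) then gives
$$z_\perp'=-\frac{Nk}{2\eta}\,z_\perp\times b\asymp Nz_\perp .$$
Since $\partial$ is bounded and $N\succ1$, this forces $z_\perp=0$, contradicting Lemma 2.

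## 8. The case where $c$ and $N$ are algebraically independent

Here $\lambda\ne0$, since otherwise $(2c+1)N^2$ would be constant. So $\mathcal K$ is algebraic over $\mathcal K_1$.

Choose an absolute value on $\mathcal K$ with $N\succ1$ that is trivial on $\mathbb C(c)$. If $N,c,c'$ are algebraically independent, choose it to be trivial on $\mathbb C(c,c')$. Take its Gauss extension to $\mathcal{KB}$, and extend that to $\mathcal F$.

By Lemma 4 this absolute value is admissible, and by construction $c$ is generic. In particular $P\asymp k\asymp c+3\asymp1$. Lemma 5 gives $w_\perp\prec w$, so Lemma 6 applies.

We shall use the following observation twice.

> $(\ast)$ If $kw_\perp=V+o(1)$ and $\lambda w_\perp=U(c)+o(1)$, where $U$ is a polynomial with basic vector coefficients, then $V=0$.

Indeed, suppose $V\ne0$. Then $w\succ w_\perp\asymp1$, so (17) holds. Multiplying it by $k$ gives
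$$4kU(c)-5(c-1)V-k(c-2)V-k^2\kappa\prec1 .$$
Since $c$ is generic, the left side vanishes identically as a polynomial in $c$. Evaluating at $c=1/3$, where $k=0$, gives $V=0$.

**Case A: $\tau=0$.** By (7) and (13), $\chi w\preceq1$ and $\chi\preceq1/(N\eta)\prec N/\eta$. If $V=0$ or $\eta\succeq N$, the second equation of (7) then gives $w_\perp\preceq\eta/N\prec N\eta$. This contradicts Lemma 6(a). Hence $V\ne0$ and $\eta\prec N$.

By Lemma 6(b), $kw_\perp=V+o(1)$. So $w\succ1$ and $\chi\prec1$. By (6), $z_3$ is basic. Since $d\log Y_3=d\log z_3-\ell$, equation (16) and Lemma 6(a) give
$$\lambda w_\perp=-d_\perp\log z_3+o(1).$$
Now $(\ast)$ gives $V=0$, a contradiction.

**Case B: $\tau\ne0$ and $\eta\preceq1$.** By Lemma 6,
$$w\asymp N\eta,\qquad kw_\perp=V+o(1),\qquad \chi\sim\frac{\tau^2}{4\eta^2},\qquad \Gamma\sim-2\chi .$$
Hence $P\lambda=\Gamma-P\chi\sim-(c+3)\chi$, and so $\lambda\sim\frac12(c+3)(\lambda+\chi)$. Since $d\lambda=dc=0$, we also get $d\log(\tau/\eta)\prec1$. By Lemma 6(a), this gives $\ell_\perp=-V+o(1)$.

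If $V\ne0$, then $w\succ1$, and (16) yields
$$\lambda w_\perp=\tfrac12(c+3)(V-\kappa)+o(1).$$
This contradicts $(\ast)$. So $V=0$.

By (6), $z_\perp'$ is now orthogonal to $z_\perp$. Thus $z_\perp\cdot z_\perp$ is basic, and it is nonzero by Lemma 2. Hence $z_\perp\succeq1$, that is, $w_\perp\succeq L$.

We also have $w_\perp\preceq1/N$. If $w\preceq1$, this follows from (15). If $w\succ1$, then $\chi\asymp\eta^{-2}\prec N/\eta$, and (7) gives $w_\perp\preceq\eta/N\preceq 1/N$.

Therefore $L\preceq1/N$, and
$$q=q_0N/L^2\succeq N^3 .$$
But every term of (9) other than $\frac32q$ is $O(N^2)$. This is a contradiction.

**Case C: $\tau\neq0$ and $\eta\succ1$.** Here $w\asymp N\eta\succ N$. Lemma 6(b) gives $\chi\prec1$, and (14) gives $\Gamma\prec1$. So $\lambda\prec1$.

Since $\lambda$ is a nonzero element of $\mathbb C(c,c')$, the absolute value is not trivial on that field. By our choice of absolute value, $c'$ is algebraic over $\mathbb C(c,N)$. Hence so are all higher derivatives of $c$, and so is $\mathcal K$.

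We have $c'=P\lambda-(2c+1)(c-1)\preceq1$ and $N'\preceq N$. The absolute value on $\mathbb C(c,N)$ is given by the degree in $N$, so $\partial$ is bounded on $\mathbb C(c,N)$. By Lemma 4, $\partial$ is bounded on $\mathcal K$, then on $\mathcal{KB}$, and then on $\mathcal F$. This contradicts Lemma 7(i).

Sections 7 and 8 exhaust all possibilities. Hence there is no point at which $(\mu+p)\Theta\omega\ne0$, and the theorem is proved. ∎

**Corollary.** *Let a shear-free perfect fluid solution have a smooth equation of state $p=p(\mu)$. Near any point where $\mu+p\neq0$ and $\omega\ne0$, the velocity $u$ is proportional to a Killing field.*

*Proof.* By the theorem, $\Theta=0$ near the point, so $u(\mu)=0$. Given the equation of state, the derivation of (1) does not require $\Theta\neq0$. All coefficients in (1) are then independent of $t$, so $\partial_t=Lu$ is a Killing field. ∎

Thus Bryant's alternative, Killing or hypersurface-orthogonal, also holds for self-gravitating shear-free barotropic fluids.
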